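# The Minimax Regret of Online Convex Optimization under Pure Differential Privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a polylogarithmic factor in $T$, the minimax regret of $\varepsilon$-differentially private online convex optimization. For Lipschitz losses on the unit ball of $\mathbb R^d$ chosen by an oblivious adversary, and for all $T$, $d$ and $\varepsilon\le1$, it is
$$\min\Big\{T,\ \sqrt{dT/\varepsilon},\ \sqrt T+d^{3/2}/\varepsilon\Big\}.$$
The lower bound is a packing argument, phrased through the guessing interpretation of maximal $(\alpha,\beta)$-leakage: we show that a learner with small regret helps an adversary to guess a hidden matrix. The upper bound comes from a new algorithm that privately learns the curvature of the losses and shapes its noise accordingly. Both bounds improve on earlier ones by polynomial factors. In particular, under pure differential privacy, online convex optimization is strictly harder than stochastic convex optimization.

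## I. Introduction

What does it cost an online learner to hide every loss that it has seen? Without privacy, the optimal regret for convex Lipschitz losses is of order $\sqrt T$ in every dimension, whether the losses are i.i.d. or arbitrary. Jain, Kothari and Thakurta [4] began the study of this problem under differential privacy (DP) [3].

For pure $\varepsilon$-DP, Smith and Thakurta [5] obtained regret $\tilde O(\sqrt{dT}/\varepsilon)$ by adding tree-structured noise to the sum of the gradients. The analysis of Kairouz *et al.* [7] sharpens this to $\tilde O(\sqrt{dT/\varepsilon})$. The best lower bound known to us is $\Omega(\sqrt T+\min\{T,d/\varepsilon\})$, which is inherited from batch optimization [8] and is nearly tight for i.i.d. losses [9]. These bounds leave open whether privacy multiplies the $\sqrt T$ term or only adds to it. They also leave open whether private online and stochastic optimization have the same rate, a question raised in [12].

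We answer both questions for pure DP. We state our lower bound in the framework of Gilani, Kurri, Kosut and Sankar [1], who place DP and maximal leakage [2] in one family of measures, each of which bounds the gain of a guessing adversary. As in a packing argument, we replace a question about privacy with a question about guessing: how much must *any* low-regret learner reveal about its losses?

### A. Main Contributions

- We prove a trade-off between regret and maximal $(\alpha,\beta)$-leakage. Regret of order $T/\sqrt K$ requires leakage of order $Kd$, for $K$ up to order $\min\{d,T\}$ (Theorem 1).
- We give an $\varepsilon$-DP algorithm with regret $O(\sqrt T+d^{3/2}\log^7(T)/\varepsilon)$ (Theorem 2).
- With Gaussian noise, the same algorithm is $(\varepsilon,\delta)$-DP and has regret $O(\sqrt T)+\tilde O(d/\varepsilon)$ (Proposition 1).
- We deduce the minimax regret under pure DP for all $T$, $d$ and $\varepsilon\le1$, up to a factor $O(\log^7T)$ (Theorem 3).

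### B. Related Work

For linear losses, Agarwal and Singh [6] showed that the cost of privacy is additive. For general convex losses under the weaker $(\varepsilon,\delta)$-DP, Kairouz *et al.* [7] obtained $\tilde O(d^{1/4}\sqrt{T/\varepsilon})$, and low-switching methods [9], [11], [12] reached $\tilde O(\sqrt T+\sqrt d\,T^{1/3}/\varepsilon^{2/3})$. Proposition 1 improves on both once $\varepsilon T\gg d^{3/2}$. Private prediction from experts has been studied in the realizable case [10] and, recently, with small-loss guarantees [13]. Experts algorithms can be run on a cover of the ball, but for general losses the resulting guarantee contains a term $\sqrt{dT}$.

Our proofs borrow several ideas. The case $\beta=1$ of Lemma 1 is due to Esposito, Gastpar and Issa [14], and its application to DP is a form of the packing argument [15]. Nested affine subspaces appear in the lower bound for chasing convex bodies [16]. Tree-structured noise comes from [17], [18]. Hessians of Gaussian smoothings, and restarts paid for by negative regret, come from bandit convex optimization [19]–[21]. We also use the log-determinant potential of [22] and a finite-dimensional case of Ramer's change of variables [23].

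### C. Organization of the Paper

Section II gives the definitions. Section III relates regret to leakage, Section IV presents the algorithm, and Section V combines the two. The longer proofs are in the appendices.

*Notation.* We write $|\cdot|$ for the Euclidean norm and $|v|_A^2=v^\top Av$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $\preceq$ is the semidefinite order. The letters $C$ and $c_0$ denote positive universal constants that may change from line to line. Throughout, $T\ge2$ and $0<\varepsilon\le1$.

## II. Overview of the Problem and the Leakage Measure

**Definition 1 (Regret).** Let $\mathcal K$ be a closed convex subset of the unit ball of $\mathbb R^d$. Convex $1$-Lipschitz losses $f_1,\dots,f_T:\mathcal K\to\mathbb R$ are fixed in advance. In round $t$, a randomized learner outputs $x_t\in\mathcal K$ and then sees $f_t$. Its regret is
$$\mathbb E\sum_{t}f_t(x_t)-\min_{u\in\mathcal K}\sum_tf_t(u).$$

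**Definition 2 (Differential privacy [3]).** A learner is $(\varepsilon,\delta)$-DP if the laws $P,P'$ of $(x_1,\dots,x_T)$ under any two loss sequences that differ in one round satisfy $P(E)\le e^\varepsilon P'(E)+\delta$ for all events $E$. It is $\varepsilon$-DP if $\delta=0$. We write $\mathsf R(T,d,\varepsilon)$ for the infimum of the worst-case regret over $\varepsilon$-DP learners when $\mathcal K$ is the unit ball.

We take the computable expression in [1, Theorem 1] as the definition of leakage.

**Definition 3 (Maximal $(\alpha,\beta)$-leakage [1]).** Let a channel have densities $p(y|x)$ with respect to a measure $\nu$. For $\alpha\in(1,\infty]$ and $\beta\in[1,\infty)$,
$$\mathcal L_{\alpha,\beta}=\sup_{x',\,P_X}\ \frac{1}{(1-1/\alpha)\beta}\log\int p(y|x')^{1-\beta}\,\big\|p(y|X)\big\|_{L^\alpha(P_X)}^{\beta}\,d\nu(y).$$

We view a learner as a channel from loss sequences to output sequences. If the learner is $\varepsilon$-DP, take $\nu$ to be its output law under the all-zero losses. Changing one round at a time shows that every density is at most $e^{\varepsilon T}$, so
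$$\mathcal L_{\infty,1}\le\varepsilon T.\tag{1}$$

We use the guessing interpretation in the following form.

**Lemma 1.** *Let the channel input $X$ be a function of a secret $U$, and let $Y$ be the output. If $\Pr[(U,y)\in E]\le q$ for every fixed $y$, then*
$$\Pr[(U,Y)\in E]\le\big(q\,e^{\mathcal L_{\alpha,\beta}}\big)^{1-1/\alpha}.$$

*Proof.* Let $h(y)=\|p(y|X)\|_{L^\alpha}$. By Hölder's inequality in $U$, the probability is at most $q^{1-1/\alpha}\int h\,d\nu$. By Hölder's inequality in $y$, we have $\int h\,d\nu\le(\int p(y|x')^{1-\beta}h^\beta d\nu)^{1/\beta}$. ∎

## III. A Trade-off Between Regret and Leakage

**Theorem 1.** *Let $\mathcal K$ be the unit ball, $d\ge16$, $\alpha\in[2,\infty]$, $\beta\ge1$ and $0<\ell\le d\min\{d,T\}/16$. Every learner with $\mathcal L_{\alpha,\beta}\le\ell$ has worst-case regret at least*
$$c_0\,T\min\big\{1,\sqrt{d/\ell}\big\}.$$

The proof is in Appendix A. The losses there confine the learner to the graph of a secret matrix $W$, and push it along a new coordinate in each of $K$ phases. A learner that keeps up reveals the action of $W$ on order $K$ independent directions, and each direction carries order $d$ nats.

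**Remark 1.** The hard losses are nonnegative and vanish at a common point. The bound therefore also holds in the realizable setting of [10].

## IV. An Algorithm that Learns Curvature Privately

Noise in the iterates is harmful only in directions where the losses are curved. In those directions, curvature also makes distant comparators bad, so the learner can afford to regularize more and add less noise. The algorithm maintains a quadratic regularizer that records this curvature.

**Parameters.** Let $L=\lceil\log_2T\rceil+1$, and let $\mathcal D$ be the set of dyadic subintervals of $\{1,\dots,2^{L-1}\}$. Each round lies in $L$ of them, and each prefix or suffix is a disjoint union of at most $L$ of them. For a large universal constant $C_0$, set
$$\zeta=\frac{4L\sqrt d}{\varepsilon},\quad\lambda=\max\{\sqrt T,\ C_0L^6\zeta d\},\quad\sigma=\frac{\zeta}{\sqrt\lambda},\quad b=40\sqrt\lambda,\quad\kappa=\frac{\sigma}{2000L^2b}.$$
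If $\lambda>T$, we output a fixed point, whose regret is at most $2T\le2\lambda$. So assume $\lambda\le T$. Then $d\le T$ and $T\ge C_0$.

**Noise.** A *vector noise* $z\in\mathbb R^d$ has density proportional to $\exp(-\sqrt d\,|z|)$. A *tree* is a family $(z_J)_{J\in\mathcal D}$ of independent vector noises. A *matrix noise* $\Xi$ is a symmetric $(d+1)\times(d+1)$ matrix with density proportional to $\exp(-\lambda\sqrt d\,\|\Xi\|_F/\zeta)$.

**Preprocessing.** Extend each loss to $\mathbb R^d$ by $x\mapsto\inf_{v\in\mathcal K}\{f_t(v)+|x-v|\}$. The extension is convex and $1$-Lipschitz, and agrees with $f_t$ on $\mathcal K$. Its value at $x$ is at least the loss at the projection of $x$ onto $\mathcal K$, because projection is nonexpansive.

Then convolve the extension with $\mathcal N(0,I/(dT^2))$. This raises each value by an amount in $[0,1/T]$ and makes the function smooth, with $\|\nabla^2f_t\|\le T\sqrt d$. From now on $f_t$ denotes this function. We may choose any $x_t\in\mathbb R^d$ and output its projection, at a total cost of $1$ in regret.

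**State.** The state consists of a vector $G\in\mathbb R^d$, a positive definite $(d+1)\times(d+1)$ matrix $Q$, and a tree. We identify a symmetric matrix of this size with the function $Q(x)=(x,1)^\top Q(x,1)$, and write
$$Q(x)=|x-c|_A^2+\mu .$$
Thus $A$ is the upper left block of $Q$. The minimizer of $\langle G,x\rangle+Q(x)$ is $y=c-\frac12A^{-1}G$.

**Algorithm.** Time is divided into *eras*. Each era starts with $G=0$, $Q=\lambda I$ and a fresh tree. When an era ends, the next one starts in the following round. Round $t$ proceeds as follows.

1. Let $y_t$ be the current value of $y$, and choose $x_t=y_t+\sigma A^{-1/2}\sum_{J\ni t}z_J$.
2. If $|x_t-c|_A>b$, discard $f_t$ and end the era. Otherwise call the round *active*. Let $g_t$ and $H_t$ be the gradient and Hessian at $x_t$ of $x\mapsto\mathbb Ef_t(x+\sigma A^{-1/2}w)$, where $w\sim\mathcal N(0,I)$. Add $g_t$ to $G$, and define the matrix $N_t$ by $N_t(x)=\kappa|x-x_t|^2_{H_t}$.
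3. If the round is active, process each $J\in\mathcal D$ with $\max J=t$, shortest first. Let $N_J$ be the sum of $N_s$ over the active rounds $s\in J$ of the current era, and let $M_J=Q^{-1/2}N_JQ^{-1/2}$. Draw a matrix noise $\Xi_J$, and let $P$ be the spectral projector of $M_J+\Xi_J$ onto the eigenvalues that are at least $1$. If $P\ne0$, make an *update*:
   - add $2\sigma A^{1/2}z$ to $G$, where $z$ is a fresh vector noise;
   - replace $Q$ by $Q^{1/2}(I+2P)Q^{1/2}$ and draw a fresh tree;
   - end the era at once if now $\mu>b^2$.

**Theorem 2.** *The algorithm is $\varepsilon$-DP, and its regret is*
$$O(\lambda)=O\Big(\sqrt T+\frac{d^{3/2}\log^7T}{\varepsilon}\Big).$$

The proof is in Appendix B.

**Proposition 1.** *For $0<\delta\le1/2$, there is an $(\varepsilon,\delta)$-DP learner with regret $O\big(\sqrt T+d\sqrt{\log(1/\delta)}\,\log^7(T)/\varepsilon\big)$.*

The proof is in Appendix C.

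**Remark 2.** The algorithm uses exact Gaussian averages of the losses. We make no claim about its running time.

## V. The Minimax Regret

**Theorem 3.** *Let $\Phi=\min\{T,\ \sqrt{dT/\varepsilon},\ \sqrt T+d^{3/2}/\varepsilon\}$. For all $T\ge2$, $d\ge1$ and $\varepsilon\in(0,1]$,*
$$c_0\,\Phi\le\mathsf R(T,d,\varepsilon)\le C\,\Phi\log^7T.$$

The proof is in Appendix D. Up to logarithmic factors, there are four regimes.

| Horizon | Minimax regret |
|---|---|
| $T\le d/\varepsilon$ | $T$ |
| $d/\varepsilon\le T\le d^2/\varepsilon$ | $\sqrt{dT/\varepsilon}$ |
| $d^2/\varepsilon\le T\le d^3/\varepsilon^2$ | $d^{3/2}/\varepsilon$ |
| $T\ge d^3/\varepsilon^2$ | $\sqrt T$ |

**Remark 3.** The method of [5], [7] is thus nearly optimal up to $T=d^2/\varepsilon$. At that horizon, the minimax regret exceeds the regret for i.i.d. losses by a factor of about $\sqrt d$.

## VI. Conclusion

Under pure DP, the price of privacy in online convex optimization grows like $\sqrt{dT/\varepsilon}$ and then saturates at $d^{3/2}/\varepsilon$. The saturation occurs when the leakage budget $\varepsilon T$ reaches $d^2$. This is the number of parameters both in the matrix hidden by the lower bound and in the matrix learned by the algorithm. We have not determined the exact power of $\log T$, and we do not claim that Proposition 1 is tight.

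## Appendix A: Proof of Theorem 1

**Construction.** Let $m=\lceil d/2\rceil$ and $K=\max\{2,\lceil(\ell+3)/m\rceil\}$. The assumptions give $K\le\min\{\lfloor d/2\rfloor,T\}$ and $K\le C\max\{1,\ell/d\}$. Let $n=\lfloor T/K\rfloor$ and $h=1/(4\sqrt K)$, and define the constant $\eta>0$ by $2e^2\eta^2=e^{-32}$.

In this appendix, $y$ denotes the first $K$ coordinates of a point $x$, and $z$ denotes the next $m$. The secret is $U=(s,W)$. Here $s$ is uniform on $\{\pm1\}^K$, and $W$ is an independent $m\times K$ matrix with i.i.d. $\mathcal N(0,1/m)$ entries. By [25], $\Pr[\|W\|>3]\le e^{-m/2}\le e^{-4}$.

If $\|W\|>3$, all losses are zero. Otherwise there are $K$ phases of $n$ rounds, followed by zero losses. The loss in phase $k$ is
$$f^{(k)}(x)=\tfrac15\big(|(y-hs)_{\le k}|+|z-Wy|\big),$$
where the subscript keeps the first $k$ coordinates. These losses are convex and $1$-Lipschitz. They all vanish at $(hs,hWs,0)$, which lies in the unit ball.

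Let $(\bar y_k,\bar z_k)$ be the corresponding coordinates of the average output in phase $k$, and put
$$e_k=\big(|(\bar y_k-hs)_{\le k}|+|\bar z_k-W\bar y_k|\big)/h .$$
By convexity, the regret averaged over $U$ is at least $\frac{nh}5\mathbb E[\mathbf 1_{\|W\|\le3}\sum_ke_k]$. If this expectation exceeds $\eta K/200$, the regret is at least $c_0T/\sqrt K$ and we are done. Suppose that it does not.

**Many phases are informative.** Call $k\in\{2,\dots,K\}$ *good* if
$$s_k(\bar y_{k-1})_k\le0\quad\text{and}\quad e_{k-1}+e_k\le\eta .$$
The sign $s_k$ is independent of everything before phase $k$. So the number of $k$ that meet the first condition stochastically dominates a $\mathrm{Bin}(K-1,1/2)$ variable, and is at least $K/4$ with probability at least $1/2$.

At most $2\sum_ke_k/\eta$ indices fail the second condition. By Markov's inequality, the probability that $\|W\|\le3$ and more than $K/8$ indices fail it is at most $0.08$. Hence, with probability greater than $1/4$, there are at least $K/8$ good indices.

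For $S\subseteq\{2,\dots,K\}$, let $Y_S$ and $Z_S$ be the matrices with columns $(\bar y_k-\bar y_{k-1})/h$ and $(\bar z_k-\bar z_{k-1})/h$, for $k\in S$. We claim that the set $S$ of good indices satisfies
$$\|WY_S-Z_S\|_F^2\le\eta^2|S|,\qquad\det\big(I+Y_S^\top Y_S/\eta^2\big)\ge(2e\eta^2)^{-|S|}.\tag{2}$$

The first inequality holds column by column. For the second, obtain $Y^\circ$ from $Y_S$ as follows: in column $k$, set the entries $j<k$ to zero and set entry $k$ to $s_k-(\bar y_{k-1})_k/h$. Each column of $D=Y_S-Y^\circ$ has norm at most $e_{k-1}+e_k\le\eta$. The rows of $Y^\circ$ indexed by $S$ form a triangular matrix whose diagonal entries have modulus at least $1$. By the Cauchy–Binet formula, $\det(Y^{\circ\top}Y^\circ)\ge1$.

With $B=\eta^2I+Y_S^\top Y_S$, we have $Y^{\circ\top}Y^\circ\preceq2(B+D^\top D)$. Therefore
$$1\le2^{|S|}\det(B)\exp\big(\|D\|_F^2/\eta^2\big)\le(2e)^{|S|}\det B,$$
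which proves (2).

**A blind guess rarely succeeds.** Let $E$ be the event that (2) holds for some $S$ with $|S|\ge K/8$. We have shown that $\Pr[E]>1/4$.

Now fix an output sequence and a set $S$ that satisfies the determinant condition. Integrating over the $m$ independent Gaussian rows of $W$ gives
$$\mathbb E\exp\Big(-\frac{m\|WY_S-Z_S\|_F^2}{2\eta^2}\Big)\le\det\big(I+Y_S^\top Y_S/\eta^2\big)^{-m/2}.$$
By Markov's inequality, the first condition in (2) has probability at most $(2e^2\eta^2)^{m|S|/2}\le e^{-2mK}$. A union bound over $S$ shows that Lemma 1 applies with $q=e^{-mK}$. Thus
$$\Pr[E]\le\big(e^{\ell-mK}\big)^{1-1/\alpha}\le e^{-3/2}<1/4,$$
a contradiction. ∎

## Appendix B: Proof of Theorem 2

Constants $C$ below do not depend on $C_0$. We write $Q_t,A_t,c_t$ for the values used in Step 1 of round $t$, and put $\hat H_t=A_t^{-1/2}H_tA_t^{-1/2}$. Within an era, $Q$ only increases, so $A\succeq\lambda I$ and $\mu\ge\lambda$. In an active round, $\lambda(1+|x_t|^2)\le Q_t(x_t)\le2b^2$, so $1+|x_t|^2\le3200$.

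We begin with two lemmas.

**Lemma 2.** *Let $f$ be smooth, convex and $1$-Lipschitz, and let $A\succeq\lambda I$. Let $g$ and $H$ be the gradient and Hessian at $x$ of $\mathbb Ef(\cdot+\sigma A^{-1/2}w)$, and let $\hat H=A^{-1/2}HA^{-1/2}$. Then $\|\hat H\|_F\le1/\zeta$. Moreover, for every $u$ and every $\theta\ge0$ with $\theta|u-x|_A\le\sigma/L$,*
$$f(x)-f(u)\le\langle g,x-u\rangle-\theta|u-x|_H^2+2\sigma^2\operatorname{tr}\hat H+|u-x|e^{-L^2/2}.$$

*Proof.* Let $\varphi(w)=f(x+\sigma A^{-1/2}w)$. Gaussian integration by parts gives $\mathbb E[\nabla\varphi(w)w^\top]=\sigma^2\hat H$. By Bessel's inequality, $\sigma^4\|\hat H\|_F^2\le\mathbb E|\nabla\varphi|^2\le\sigma^2/\lambda$. This is the first claim.

Let $v=A^{1/2}(u-x)/\sigma$ and $r(w)=\varphi(0)-\varphi(w)+\langle\nabla\varphi(w),w\rangle$. By convexity, $r\ge0$ and $\mathbb Er\le\sigma^2\operatorname{tr}\hat H$, and for every $w$,
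$$\varphi(v)\ge\varphi(0)+\langle\nabla\varphi(w),v\rangle-r(w).$$
Multiply this by $1+\psi(\theta\langle v,w\rangle)$, where $\psi$ clips to $[-1,1]$, and take expectations. The weight lies in $[0,2]$ and has mean $1$. Without clipping, the middle term would contribute exactly $\langle g,u-x\rangle+\theta|u-x|_H^2$. Since $|\langle\nabla\varphi,v\rangle|\le|u-x|$ and $\theta|v|\le1/L$, clipping changes it by at most $|u-x|\,\mathbb E(|w_1|/L-1)_+\le|u-x|e^{-L^2/2}$. ∎

**Lemma 3.** *Let $V:\mathbb R^d\to\mathbb R^d$ be $\Lambda$-Lipschitz with $|V|\le B$. For $w\sim\mathcal N(0,I)$, let $\Delta=\langle V(w),w\rangle-\operatorname{div}V(w)$. Then $\mathbb E\Delta=0$ and*
$$\mathbb E\exp\frac{|\Delta|}{2(B+\Lambda\sqrt d)}\le3.$$

*Proof.* The first claim is integration by parts. For $|\theta|\le1/(2\Lambda)$, the map $w\mapsto w-\theta V(w)$ is a bi-Lipschitz bijection. Changing variables gives
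$$\mathbb E\big[e^{\theta\langle V,w\rangle-\theta^2|V|^2/2}\det(I-\theta\nabla V)\big]=1.$$
The power series of the logarithm gives $\log\det(I-\theta\nabla V)\ge-\theta\operatorname{div}V-d\theta^2\Lambda^2$. Hence $\mathbb Ee^{\theta\Delta}\le\exp(\theta^2(B^2/2+d\Lambda^2))$. Take $\theta=\pm1/(2(B+\Lambda\sqrt d))$. ∎

### A. Privacy

Let $s$ be an active round. For $v\in\mathbb R^d$ and $a\in\mathbb R$,
$$|v-ax_s|_{A_s}^2\le2|v-ac_s|_{A_s}^2+2a^2b^2\le3200\,(v,a)^\top Q_s(v,a).$$
So for every $Q\succeq Q_s$, the matrix $F=A_s^{1/2}[\,I,\,-x_s]\,Q^{-1/2}$ satisfies $\|F\|^2\le3200$. By Lemma 2,
$$\|Q^{-1/2}N_sQ^{-1/2}\|_F=\kappa\|F^\top\hat H_sF\|_F\le3200\kappa/\zeta\le1/\lambda.\tag{3}$$

Consider two loss sequences that differ in round $s$. Draw each noise variable when it is first needed, and condition on those drawn up to the choice of $x_s$. If $s$ is not active, the two runs coincide. Otherwise the loss enters only through $(g_s,N_s)$ in the first run and $(g_s',N_s')$ in the second. Put $v=A_s^{-1/2}(g_s'-g_s)/(2\sigma)$, so that $|v|\le1/\zeta$.

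The second run produces the same outputs as the first run does with the following translated noises.

- Partition $\{s+1,\dots,2^{L-1}\}$ into at most $L$ dyadic intervals, and subtract $v$ from their noises in the current tree. None of these has been used yet.
- Add $v$ to the noise $z$ of the next update in this era, if there is one. After that update, the two runs have the same $G$.
- For each $J\ni s$ processed in this era, add $Q^{-1/2}(N_s'-N_s)Q^{-1/2}$ to $\Xi_J$, where $Q$ is the matrix at that moment.

Each translation is determined before the translated variable is drawn. By (3), the joint density of the noises changes by a factor of at most
$$\exp\big((L+1)\sqrt d/\zeta+2L\sqrt d/\zeta\big)\le e^\varepsilon .$$
So the algorithm is $\varepsilon$-DP.

### B. A good event

Fix a best point $u\in\mathcal K$ for the original losses. It is not random.

On an $n$-dimensional Euclidean space, the density proportional to $e^{-|z|}$ is that of a standard Gaussian vector times an independent $\chi_{n+1}$ variable. Indeed, both have characteristic function $(1+|\xi|^2)^{-(n+1)/2}$. Thus $z_J=\rho_Jw_J$, with $w_J\sim\mathcal N(0,I)$ and $d\rho_J^2\sim\chi^2_{d+1}$ independent. The matrix noises have a similar representation.

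An *epoch* is a maximal run of rounds that use the same tree. For an epoch that starts in round $a$, define its *frozen run* by repeating Step 1 and the addition of $g_t$ to $G$ until round $T$, with no tests and no updates. It agrees with the algorithm throughout the epoch. In the frozen run, for $t\in J\cap[a,T]$, put
$$V_{J,t}=\sum_{s\in J\cap[a,t]}A^{-1/2}g_s .$$

Regard $V_{J,t}$ as a function of $w_J$, with all other noises fixed. The value of $y$ in the first round of $J\cap[a,T]$ does not depend on $w_J$. So the Jacobian of $A^{1/2}x_s$, for $s\in J\cap[a,T]$, is $\sigma\rho_J\Pi_s$, where $\Pi_s=I$ in that first round and $\Pi_{s+1}=(I-\hat H_s/2)\Pi_s$. By Lemma 2, $0\preceq\hat H_s\preceq I$, so $\|\Pi_s\|\le1$. Since
$$\nabla V_{J,t}=\sigma\rho_J\sum_s\hat H_s\Pi_s=2\sigma\rho_J(I-\Pi_{t+1}),$$
we obtain
$$\|\nabla V_{J,t}\|\le4\sigma\rho_J,\qquad\operatorname{div}V_{J,t}\le\sigma\rho_J\sum_{s\in J\cap[a,t]}\operatorname{tr}\hat H_s.\tag{4}$$
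Let $\Delta_{J,t}$ be the variable of Lemma 3 for the projection of $V_{J,t}$ onto the ball of radius $10b$.

Let $\mathcal G$ be the event that all of the following hold.

- **(G1)** Every vector noise that is used has $\rho\le C\sqrt L$ and $|z|\le CL\sqrt d$.
- **(G2)** Every matrix noise has $\|\Xi_J\|\le\eta:=CL\zeta d/\lambda$.
- **(G3)** For every processed $J$ and $1\le j<L$, with $v=Q^{1/2}(u,1)$ evaluated just before $J$ is processed,
$$|M_J\Xi_J^jv|\le\|\Xi_J\|^j\Big(|M_Jv|+|v|\sqrt{CL\operatorname{tr}(M_J^2)/d}\Big).$$
- **(G4)** For every epoch and all $J,t$, we have $|\Delta_{J,t}|\le CL(b+\sigma\rho_J\sqrt d)$.

For a suitable $C$, we have $\Pr[\mathcal G^c]\le T^{-8}$ by a union bound over polynomially many events. Conditions (G1) and (G2) follow from the Gaussian representation and the standard tail bounds for $\chi$ variables and Gaussian matrices [25]. Condition (G4) follows from Lemma 3 and (4).

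For (G3), split $\Xi_J^jv$ into a multiple of $v$ and a vector orthogonal to $v$. Both parts have norm at most $\|\Xi_J\|^j|v|$. The noise is independent of $M_J$ and $v$, and its law is invariant under orthogonal conjugation. So the direction of the second part is uniform on the unit sphere of the $d$-dimensional space $v^\perp$. By the spherical cap bound, its squared inner product with each unit eigenvector of $M_J$ is at most $CL/d$ with the required probability.

Sections C and D, and the bound for one era in Section E, are deterministic on $\mathcal G$. For large $C_0$, we have $\eta\le1/4$, and (G1) gives $L\sigma|z|\le\sqrt\lambda$ and $\sigma\rho\sqrt d\le\sqrt\lambda$. In particular $|x_t-y_t|_A\le\sqrt\lambda$.

Put $\gamma=|y-c|_A=\frac12|G|_{A^{-1}}$. At the start of an active round, $\gamma\le b+\sqrt\lambda$. The gradient and the update noises of that round add at most $2\sqrt\lambda$, and increasing $Q$ cannot increase $\gamma$. Also, an update at most triples $Q$. Hence at all times
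$$\gamma\le2b,\qquad\mu\le3b^2.\tag{5}$$
When the algorithm ends an era, either $\gamma\ge b/2$ or $\mu>b^2$.

### C. The regularizer tracks the curvature

Fix an era. Sums over $s$ run over its active rounds, and $N=\sum_sN_s$.

**Lower bound on $Q$.** We claim that $M_J\preceq4I$ when $J$ is processed, and that $N_J\preceq2Q$ from then on. For a single round, the first statement follows from (3). For a longer interval, it follows from the second statement for its two halves. Given the first statement,
$$M_J\preceq(M_J+\Xi_J)+\eta I\preceq(1+\eta)I+(3+\eta)P\preceq2(I+2P),$$
which proves the second.

Let $S_s=\lambda I+\sum_{s'\le s}N_{s'}$. Decomposing $\{1,\dots,s-1\}$ into dyadic intervals and using (3) for $N_s$, we get $S_s\preceq4LQ_s$. Also $\|N_s\|\le3200\kappa T\sqrt d\le T^2$. The inequality $\operatorname{tr}(S_s^{-1}N_s)\le\log\det S_s-\log\det(S_s-N_s)$ telescopes, so
$$\kappa\sum_s\operatorname{tr}\hat H_s\le\sum_s\operatorname{tr}(Q_s^{-1}N_s)\le4L(d+1)\log(1+T^3)\le CdL^2.\tag{6}$$
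The first inequality holds because $Q_s^{-1}\succeq\operatorname{diag}(A_s^{-1},0)$.

Each round lies in $L$ intervals, and $Q$ increases. Therefore
$$\sum_J\operatorname{tr}M_J\le CdL^3.\tag{7}$$
An update requires $\|M_J\|\ge1-\eta$. So the era has at most $CdL^3$ updates and at most $CdL^3$ epochs.

**Upper bound on $Q(u)$.** Consider the processing of an interval, and drop the subscript $J$. For every vector $v'$,
$$|Pv'|\le|P(M+\Xi)v'|\le|Mv'|+|P\Xi v'|.$$
Iterate this $L$ times, starting from $v=Q^{1/2}(u,1)$. By (G2) and (G3),
$$|Pv|\le\sum_{j=0}^{L-1}|M\Xi^jv|+\eta^L|v|\le\tfrac43|Mv|+C\eta|v|\sqrt{L\operatorname{tr}(M^2)/d}+T^{-2}|v|.$$
We have $M^2\preceq4M$, $v^\top Mv=N_J(u)$ and $|v|^2=Q(u)$. So $Q(u)$ increases by
$$2|Pv|^2\le43N_J(u)+\big(C\eta^2L\operatorname{tr}(M_J)/d+6T^{-4}\big)Q(u).$$
By (7), the coefficients of $Q(u)$ sum to at most $C\eta^2L^4+CT^{-3}$, which is less than $\log2$ for large $C_0$. Initially $Q(u)\le2\lambda$. Hence the final value $\Theta$ of $Q(u)$ in the era satisfies
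$$\Theta\le4\lambda+100L\,N(u).\tag{8}$$
Since $N(u)\le2T^3$, it follows from (5) and (8) that $|y-u|_A\le2b+\sqrt\Theta\le T^2$ at all times.

### D. The correlation between gradients and noise

Consider an epoch whose active rounds are $a,\dots,e$. Then
$$\sum_{t=a}^e\langle g_t,x_t-y_t\rangle=\sigma\sum_{J:\,J\cap[a,e]\ne\emptyset}\rho_J\big\langle V_{J,\min(e,\max J)},\,w_J\big\rangle.\tag{9}$$
Each $V$ here equals $2A^{1/2}$ times a difference of two values of $y$, so $|V|\le8b$ by (5). The projection in the definition of $\Delta$ is therefore inactive, and each inner product equals $\Delta+\operatorname{div}V$.

The round $e$ depends on the noise, so these terms $\Delta$ need not have mean zero. We compare them with $\Delta_J:=\Delta_{J,\min(T,\max J)}$. Let
$$X_{\rm epoch}=\sigma\sum_J\rho_J\Delta_J,$$
where the sum is over the intervals whose noise is used in Step 1 during the epoch.

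The terms of this sum differ from the $\Delta$ terms in (9) only for intervals that contain $e+1$. There are at most $L$ such intervals, and by (G1) and (G4) each discrepancy is at most $CL^{3/2}\sigma\sqrt\lambda=CL^{3/2}\zeta$. Using (4) for the divergences, we obtain
$$\sum_{t=a}^e\langle g_t,x_t-y_t\rangle\le X_{\rm epoch}+CL^3\zeta+CL^2\sigma^2\sum_{t=a}^e\operatorname{tr}\hat H_t.\tag{10}$$

### E. Regret

**One era.** Suppose the era has $n$ active rounds, and let $\gamma,\mu,\Theta$ denote final values. Consider the potential
$$\Psi=\min_x\{\langle G,x\rangle+Q(x)\}=\langle G,c\rangle-\tfrac14|G|^2_{A^{-1}}+\mu .$$
It starts at $\lambda>0$ and does not decrease when $Q$ increases. Adding a vector $g$ to $G$ changes it by $\langle g,y\rangle-\frac14|g|^2_{A^{-1}}$. At the end of the era, the Cauchy–Schwarz inequality gives
$$\Psi-\langle G,u\rangle\le2\gamma\sqrt\Theta-\gamma^2+\mu .$$
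For each update, let $X_{\rm update}=-\langle2\sigma A^{1/2}z,\,y-u\rangle$, with $A$ and $y$ evaluated just before the update. Summing over all vectors added to $G$ gives
$$\sum_s\langle g_s,y_s-u\rangle\le2\gamma\sqrt\Theta-\gamma^2+\mu+\frac n{4\lambda}+\sum_{\rm updates}\big(\sigma^2|z|^2+X_{\rm update}\big).\tag{11}$$

In every active round, $|u-x_s|_{A_s}\le\sqrt\Theta+b$. So Lemma 2 applies with $\theta=\sigma/(L(\sqrt\Theta+b))$, and its last term is at most $58e^{-L^2/2}\le1/T$. By (8) and the choice of $\kappa$,
$$\theta\sum_s|u-x_s|^2_{H_s}=\frac\theta\kappa N(u)\ge\frac{20b\,\Theta}{\sqrt\Theta+b}-80\lambda.\tag{12}$$

We next check that
$$\frac{20b\,\Theta}{\sqrt\Theta+b}\ge2\gamma\sqrt\Theta-\frac{\gamma^2}2+2\mu.\tag{13}$$
If $\sqrt\Theta\le4b$, the left side is at least $4\Theta\ge2\Theta+2\mu$, and $2\Theta\ge2\gamma\sqrt\Theta-\gamma^2/2$. Otherwise the left side is at least $16b\sqrt\Theta\ge4b\sqrt\Theta+48b^2$, and (13) follows from (5).

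Three kinds of error terms remain: the traces in Lemma 2 and (10), the terms $CL^3\zeta$ in (10), and the terms $\sigma^2|z|^2$ in (11). By (6), (G1) and the bound on the number of updates, their sum is at most
$$CL^2\frac{\sigma^2}{\kappa}\,dL^2+CdL^3\big(L^3\zeta+\sigma^2L^2d\big)\le CL^6\zeta d+\frac{CL^5\zeta^2d^2}{\lambda}\le\lambda$$
for large $C_0$. Combining Lemma 2 with (10)–(13), we get
$$\sum_s\big(f_s(x_s)-f_s(u)\big)\le81\lambda-\frac{\gamma^2}2-\mu+\frac n{4\lambda}+\frac nT+\sum X_{\rm epoch}+\sum X_{\rm update}.$$

**All eras.** An era has at most one inactive round, in which the projected output has regret at most $2$. If the algorithm ends the era, then $\gamma^2/2+\mu\ge b^2/8=200\lambda\ge81\lambda+2$. So only the last era contributes a term of order $\lambda$.

Let $X$ be the sum of all terms $X_{\rm epoch}$, and of the terms $X_{\rm update}$ for updates that begin with $|y-u|_A\le T^2$. On $\mathcal G$, this includes every update. Since $T/\lambda\le\lambda$, the realized regret on $\mathcal G$ is at most $C\lambda+X$.

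We claim that $\mathbb EX=0$. Write the first part of $X$ as a sum over all pairs $(a,J)$, each multiplied by the indicator that an epoch starts in round $a$ and uses $z_J$. This indicator is determined before $z_J$ is first used, so it does not depend on $w_J$. The losses are fixed in advance, so Lemma 3 gives each term conditional mean zero. Each update term is linear in a fresh symmetric noise, with a coefficient and an indicator that are determined beforehand. This proves the claim.

There are $O(T^2)$ terms of the first kind, each of $L^2$ norm $O(T)$ by Lemma 3. There are $O(T)$ terms of the second kind, each of $L^2$ norm $O(T^3)$. Hence $(\mathbb EX^2)^{1/2}\le CT^4$, and
$$\mathbb E[X\mathbf 1_{\mathcal G}]=-\mathbb E[X\mathbf 1_{\mathcal G^c}]\le CT^4\Pr[\mathcal G^c]^{1/2}\le C.$$
Outside $\mathcal G$, the realized regret is at most $2T$. The expected regret is therefore $O(\lambda)$. ∎

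## Appendix C: Proof of Proposition 1

Set $\zeta=8\sqrt{L\log(1/\delta)}/\varepsilon$, and define $\lambda,\sigma,b,\kappa$ from $\zeta$ as before. Let the vector noises be standard Gaussian. Let the matrix noises be $\zeta/\lambda$ times a symmetric matrix that is standard Gaussian for the Frobenius inner product.

In units of the standard deviation, Appendix B-A makes at most $L+1$ translations of norm at most $1/\zeta$, and at most $L$ of norm at most $2/\zeta$. By adaptive composition, the algorithm is $\varrho$-zero-concentrated DP with $\varrho=3L/\zeta^2$. This implies $(\varrho+2\sqrt{\varrho\log(1/\delta)},\delta)$-DP [24], and the first parameter is at most $\varepsilon$.

The new noises are independent and rotation invariant, and they satisfy (G1) and (G2) with the same probability, with $\rho_J=1$. The regret analysis used $\zeta$ only through $\zeta\ge1$ and $\lambda\ge C_0L^6\zeta d$. It therefore applies unchanged and gives regret $O(\lambda)$. ∎

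## Appendix D: Proof of Theorem 3

**Upper Bound:** A constant output has regret at most $2T$, and Theorem 2 gives the third term of $\Phi$.

For the second term, we recall the argument of [5], [7]. Use one tree, with $\zeta$ as in Section IV. For a parameter $\lambda'>0$, let $x_t$ be the projection onto $\mathcal K$ of
$$-\frac1{\lambda'}\Big(\sum_{s<t}g_s+\zeta\sum_{J\ni t}z_J\Big),$$
where $g_s$ is a subgradient of $f_s$ at $x_s$ of norm at most $1$. A change in one loss is absorbed by translating at most $L$ unused noises by at most $2/\zeta$ each, so this learner is $\varepsilon$-DP.

The same formula without noise is follow-the-regularized-leader. Its regret on the linear losses $\langle g_t,\cdot\rangle$ is at most $\lambda'/2+T/\lambda'$, for every gradient sequence. Since $\mathbb E|z_J|=\sqrt d$, the noise moves each point by at most $\zeta L\sqrt d/\lambda'$ in expectation. The regret is thus at most $\lambda'/2+T(1+4L^2d/\varepsilon)/\lambda'$, which is $O(L\sqrt{dT/\varepsilon})$ for the best $\lambda'$.

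**Lower Bound:** Write $x^{(1)}$ for the first coordinate of $x$. The losses $\pm x^{(1)}$ with independent random signs force regret at least $\sqrt{T/2}$. It remains to prove a lower bound of $c_0\min\{T,\sqrt{dT/\varepsilon},d^{3/2}/\varepsilon\}$.

Suppose $d\ge16$. Let $T'=\min\{T,\lfloor d^2/(16\varepsilon)\rfloor\}$, and use zero losses after round $T'$. By (1), Theorem 1 applies to the first $T'$ rounds with $\ell=\varepsilon T'$. It gives regret at least $c_0\min\{T',\sqrt{dT'/\varepsilon}\}$, as required.

Suppose $d<16$. Let $n=\min\{T,\lceil1/\varepsilon\rceil\}$, and consider the two sequences that repeat $1+x^{(1)}$ or $1-x^{(1)}$ for $n$ rounds and are zero afterwards. The realized regrets are the nonnegative quantities $\sum_{t\le n}(1\pm x_t^{(1)})$, which add up to $2n$. By privacy, the expectation of each is at least $e^{-2}$ times its expectation under the all-zero losses. One of the two regrets is therefore at least $e^{-2}n$. ∎
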